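\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\nc}{\newcommand}
\nc{\BA}{{\mathbb A}} \nc{\BC}{{\mathbb C}} \nc{\BN}{{\mathbb N}}
\nc{\BO}{{\mathbb O}} \nc{\BP}{{\mathbb P}} \nc{\BQ}{{\mathbb Q}}
\nc{\BZ}{{\mathbb Z}}
\nc{\CA}{{\mathcal A}} \nc{\CC}{{\mathcal C}} \nc{\CE}{{\mathcal E}}
\nc{\CF}{{\mathcal F}} \nc{\CO}{{\mathcal O}} \nc{\CQ}{{\mathcal Q}}
\nc{\CZ}{{\mathcal Z}}
\nc{\fD}{{\mathfrak D}} \nc{\fX}{{\mathfrak X}} \nc{\fg}{{\mathfrak g}}
\nc{\fh}{{\mathfrak h}} \nc{\fl}{{\mathfrak l}} \nc{\fp}{{\mathfrak p}}
\nc{\fr}{{\mathfrak r}} \nc{\fs}{{\mathfrak s}} \nc{\fu}{{\mathfrak u}}
\nc{\cg}{\check{\mathfrak g}} \nc{\cm}{\check{\mathfrak m}} \nc{\ce}{\check e}
\nc{\Eu}{\operatorname{Eu}} \nc{\ev}{\operatorname{ev}}
\nc{\add}{\operatorname{add}} \nc{\Sym}{\operatorname{Sym}}
\nc{\Aut}{\operatorname{Aut}} \nc{\rk}{\operatorname{rk}}
\nc{\sgn}{\mathrm{sgn}} \nc{\Bun}{\mathrm{Bun}} \nc{\spc}{\mathrm{sp}}
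\nc{\lbr}{\{\!\{} \nc{\rbr}{\}\!\}}

\begin{document}

\title[Singular supports on parabolic Quasimaps' spaces]
{The singular supports of IC sheaves on parabolic Quasimaps' spaces
and special nilpotent orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a simply connected complex semisimple group, and let $P\subset G$
be a parabolic subgroup with Levi factor $M$. The maps of a given degree
$\theta$ from $\BP^1$ to $G/P$ form a smooth variety, and Drinfeld's space of
quasimaps $\CQ_\theta$ compactifies it. For the variety of complete flags of
$SL_n$, Finkelberg, Kuznetsov and Mirkovi\'c \cite{fkm} proved that the
intersection cohomology sheaf $IC_\theta$ of $\CQ_\theta$ has irreducible
singular support. Their argument relies on Laumon's resolution, which is small
by \cite{k}. In this note we compute the singular support, with its
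multiplicities, for all $G$, $P$ and $\theta$.

The answer (Theorem \ref{main}) involves the Langlands dual Lie algebras
$\cm\subset\cg$. The singular support is irreducible for all $\theta$
{\em if and only if the principal nilpotent element of $\cm$ is special in
$\cg$} in the sense of Lusztig. This is so for the Borel subgroup of any $G$
and for every parabolic subgroup of $SL_n$, but not for the three-dimensional
quadric. In general every multiplicity is an explicit product of binomial
coefficients $\binom rk$ with $r\le4$. The same formula holds for Drinfeld's
compactification $\overline{\Bun}_P$ over a curve of any genus.

\subsection{}
The stalks of $IC_\theta$ were found in \cite{bfgm}. Our main step is a
product formula for the local Euler obstruction of $\CQ_\theta$
(Theorem \ref{euler}). We push the Euler obstruction of a space of two-pointed
quasimaps forward to $G/P$, and show that the characteristic cycle of the
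result contains no Richardson covectors. This imposes a linear relation on its
values at the torus fixed points, and the relation is the required formula.

Torus localization was applied to Euler obstructions by Rossmann \cite{r} and
by Evens and Mirkovi\'c \cite{em}. The description of conormal directions by
Higgs fields goes back to Laumon \cite{la}. The sum over multiple covers in
\ref{fixed} parallels the computation of the quantum cohomology of $T^*(G/P)$
in \cite{bmo} and \cite{su}; the constants $a_\gamma$ of \ref{stalks} occur in
the latter paper.

\section{Reductions of the main theorem}

\subsection{Notations}

\subsubsection{}
We fix a maximal torus $T\subset M$ and a Borel subgroup $T\subset B\subset P$.
Let $U$ and $U^-$ be the unipotent radicals of $P$ and of the opposite
parabolic $P^-$, and let $R(U)$ be the set of roots of $U$. We set $Y=G/P$ and
denote its base point by $o$.

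Let $J$ be the set of simple roots not belonging to $M$. For $j\in J$ let
$V_j$ be the fundamental representation of highest weight $\varpi_j$, with
highest vector $v_j$. Thus $Y\subset\BP:=\prod_j\BP(V_j)$. The {\em degree} of
a root $\alpha$, or of its coroot $\check\alpha$, is
$\bar\alpha=(\langle\varpi_j,\check\alpha\rangle)_{j\in J}\in\BZ[J]$. We write
$\gamma>0$ if $0\ne\gamma\in\BN[J]$. Such an element is {\em primitive} if the
greatest common divisor of its coordinates is 1.

\subsubsection{}
A {\em quasimap} of degree $\theta=(\theta_j)\in\BN[J]$ from a projective
nodal curve $C$ to $Y$ consists of line bundles $L_j$ of degrees $\theta_j$ and
sections $s_j\in H^0(C,L_j)\otimes V_j$. Outside a finite set of smooth points
all the $s_j$ must be nonzero and define a map to $Y$. This map extends to
$\bar s:C\to Y$. The orders of vanishing of the $s_j$ form the {\em defect}
$\sum_{i=1}^n\gamma_ix_i$, where $\gamma_i>0$ and the points $x_i$ are
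distinct. The multiset $\Gamma=\lbr\gamma_1,\dots,\gamma_n\rbr$ is the
{\em type} of $s$. A quasimap without defect is just a map.

For $C=\BP^1$ the quasimaps form a closed subvariety
$$\CQ_\theta\subset\BP_\theta:=\prod_j
\BP\bigl(H^0(\BP^1,\CO(\theta_j))\otimes V_j\bigr).$$
All our spaces carry the reduced structure. The maps form a smooth irreducible
dense open subset of $\CQ_\theta$ (see \cite{th}, and \cite{bg} or
\cite[\S1]{bfgm}). Hence for every $\Gamma$ with $\sum\gamma_i\le\theta$ the
quasimaps of type $\Gamma$ form a nonempty smooth irreducible stratum
$\fD_\Gamma$.

\subsubsection{}
The roots of $\cg$ are the coroots of $G$, so the degree defines a grading
$\cg=\bigoplus_{\gamma\in\BZ[J]}\cg_\gamma$ with $\cg_0=\cm$. Let $\ce\in\cm$
be a principal nilpotent element. A subgroup $\Sigma\subset\BZ[J]$ gives a
reductive subalgebra $\cg_\Sigma=\bigoplus_{\gamma\in\Sigma}\cg_\gamma$, of
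which $\cm$ is a Levi subalgebra. Let $\BO$ be the orbit of $\ce$ in
$\cg_\Sigma$, and let $\BO^\spc$ be the smallest special nilpotent orbit of
$\cg_\Sigma$ whose closure contains $\BO$. We define nonnegative integers
$$\delta(\Sigma)=\tfrac12(\dim\BO^\spc-\dim\BO),\qquad
r_\beta=\delta(\BZ\beta)\quad\text{for primitive }\beta>0.$$

\subsubsection{}\label{constr}
For a subvariety $X$ of a smooth variety, let $\Lambda_X$ be the closure of
the conormal bundle to its smooth part, and let $\Eu_X$ be its local Euler
obstruction. The latter is a local analytic invariant of $X$; it equals 1 at
smooth points and is multiplicative in products. The functions $\Eu_X$ form a
basis of the $\BQ$-valued constructible functions, and the characteristic
cycle is defined by $SS(\Eu_X)=(-1)^{\dim X}\Lambda_X$. The cycle $SS$ of a
perverse sheaf is that of its stalkwise Euler characteristic. It is effective.

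For a constructible function $\Psi$ and a function $f$ holomorphic near $p$ we
put $\Phi_f\Psi(p)=\Psi(p)-\int\Psi\,d\chi$, where the integral is over the
Milnor fiber of $f$ at $p$. The operation $\Phi$ commutes with proper direct
images and smooth inverse images. We need two cases of the index formula of
Dubson, L\^e, Ginzburg and Sabbah (see \cite{sch}).

a) If $d_pf$ lies outside the support of $SS(\Psi)$, then $\Phi_f\Psi(p)=0$.

b) Suppose that $p$ is a smooth point of $X$ and a nondegenerate critical point
of $f|_X$, and that $d_pf$ lies on no component of $SS(\Psi)$ other than
$\Lambda_X$. Then $\Phi_f\Psi(p)$ is the multiplicity of $\Lambda_X$ in
$SS(\Psi)$. We call such an $f$ a {\em test function} for $X$.

\subsection{}\label{main}
{\bf Theorem.} {\em For all $G$, $P$ and $\theta$ we have
$$SS(IC_\theta)=\sum_{\Gamma=\lbr k_1\beta_1,\dots,k_n\beta_n\rbr}
\binom{r_{\beta_1}}{k_1}\cdots\binom{r_{\beta_n}}{k_n}\
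\overline{T^*_{\fD_\Gamma}\BP_\theta}.$$
The sum runs over all strata, each element of $\Gamma$ being written as a
multiple of a primitive one. Moreover, $\sum_\beta r_\beta=\delta(\BZ[J])$.}

\medskip

{\bf Corollary.} {\em The cycle $SS(IC_\theta)$ is irreducible iff $r_\beta=0$
for all primitive $\beta\le\theta$. It is irreducible for all $\theta$ iff
$\ce$ is special in $\cg$.} $\Box$

\subsubsection{Remark}
The number $r_\beta$ depends only on the Levi subalgebra $\cg_{\BZ\beta}$, in
which $\cm$ has corank at most one. So it is enough to list its values for
simple $G$ and maximal $P$. They are read off from the classification of
special orbits \cite{ca}, \cite{cm}. Here are all the nonzero ones. The
numbering is Bourbaki's, and $OG$, $IG$ are the orthogonal and symplectic
Grassmannians.
{\small
$$\begin{array}{l|l|l|c}
G/P&\BO\subset\cg&\BO^\spc&r\\ \hline
OG(a,2n+1),\ a\text{ odd},\ 3a<2n&(2n-2a,a,a)&(2n-2a,a+1,a-1)&1\\
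IG(a,2n),\ a\text{ even},\ 3a>2n&(a,a,2n-2a+1)&(a+1,a-1,2n-2a+1)&1\\
OG(a,2n),\ a\text{ even},\ 3a<2n&(2n-2a-1,a,a,1)&(2n-2a-1,a+1,a-1,1)&1\\
G_2/P_1,\ G_2/P_2&\tilde A_1,\ A_1&G_2(a_1)&1,\ 2\\
F_4/P_2,\ F_4/P_3&A_2+\tilde A_1,\ \tilde A_2+A_1&F_4(a_3)&3,\ 2\\
E_6/P_2,\ E_6/P_4&A_5,\ 2A_2+A_1&E_6(a_3),\ D_4(a_1)&1,\ 2\\
E_7/P_1,\ E_7/P_3&D_6,\ A_5+A_1&E_7(a_3),\ E_7(a_5)&1,\ 2\\
E_8/P_1,\ E_8/P_2,\ E_8/P_8&D_7,\ A_7,\ E_7&E_8(a_5),\ E_8(b_6),\ E_8(a_3)&1\\
E_8/P_5,\ E_8/P_7&A_4+A_3,\ E_6+A_1&E_8(a_7),\ E_8(b_5)&4,\ 2
\end{array}$$}

The rest of this section reduces the Theorem to a statement on limits of
conormal spaces and a statement on Weyl groups.

\subsection{Based quasimaps}\label{based}
A {\em chain} is a nodal curve made of one or several projective lines in a
row, with distinct smooth marked points $0$ and $\infty$ on the first and the
last component. Let $\CC\to S$ be a family of chains over a smooth base. Let
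$L_j$ be line bundles on $\CC$, trivialized along $\infty$, of relative degree
$\theta_j$, and of nonnegative degree on every component of every fiber. The
collections $s_j\in H^0(\CC_b,L_j)\otimes V_j$ with $s_j(\infty)=v_j$ form an
affine bundle $\CA\to S$. Let $\CZ\subset\CA$ be the locally closed subset of
quasimaps. Evaluation at $0$ gives a map $\ev$ to $\BP$, defined on the open
part of $\CA$ where all $s_j(0)\neq0$.

For the single curve $\BP^1$ with coordinate $t$ we write
$Z^\theta\subset A^\theta$ instead of $\CZ\subset\CA$. Here $s_j$ is a
$V_j$-valued polynomial with leading term $t^{\theta_j}v_j$. Near a quasimap
without defect at $\infty$, the $G$-action identifies $\CQ_\theta$ locally with
$Y\times Z^\theta$. The quasimaps with constant $\bar s$ form the configuration
space $\BA^\theta=\prod_j\Sym^{\theta_j}\BA^1\subset Z^\theta$. For $\theta>0$
let $\Delta\cong\BA^1$ be its main diagonal, and let $z_\theta\in\Delta$ be the
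point $s_j=(t-1)^{\theta_j}v_j$. The translations of $t$ act on all these
spaces.

\subsection{Factorization}\label{fact}
We need the factorization property of \cite{fm}, \cite{bfgm} for families of
chains, so we include the argument.

\medskip

{\bf Proposition.} {\em Let $p\in\CZ$ lie over $b\in S$ and have type
$\lbr\gamma_1,\dots,\gamma_n\rbr$. For some $d$ there is an isomorphism of
analytic germs over $S$
$$(\CZ,p)\cong(S,b)\times(\BC^d,0)\times\prod_i(Z^{\gamma_i},z_{\gamma_i}),$$
under which the type of a quasimap is the union of the types of its
components.}

\begin{proof}
Let $\sum\gamma_ix_i$ be the defect of $p$. After applying a generic element of
$U$ we may assume that $\bar p$ sends the nodes and the points $x_i$ to the big
cell $U^-o$. For $s$ near $p$ let $D_j$ be the zero divisor of the highest
weight coordinate of $s_j$. The union $D$ of these divisors avoids the nodes
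and $\infty$. Outside $D$ we have $\bar s=u\cdot o$ for a unique map $u$ to
$U^-$. Thus $s$ amounts to the divisors $D_j$ together with a map $u$ such that
$u(\infty)=1$ and the poles of $uv_j$ are bounded by $D_j$. The defect is the
difference between $D_j$ and the polar divisor of $uv_j$.

The bound on the poles and the defect depend only on the {\em principal part}
of $u$, that is, on its germ along $D$ modulo left multiplication by
holomorphic germs with values in $U^-$. A principal part is the gluing datum of
a $U^-$-torsor. The group $U^-$ is an iterated extension of additive groups,
and a chain has $H^0(\CO)=\BC$, $H^1(\CO)=0$. So the torsor has a unique
trivialization with a prescribed value at $\infty$. Hence each principal part
comes from exactly one $u$ with $u(\infty)=1$, and the same holds in families.

Choose a relative coordinate near each point $x$ of the set $D$ attached to
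$p$. We have shown that $(\CZ,p)$ is the product of $(S,b)$ and of the
deformation spaces of the divisors and the principal part at these points. The
same description for $\BP^1$ identifies the factor at $x$ with a germ of
$Z^\nu$, where $\nu_j$ is the multiplicity of $x$ in $D_j$. If $x=x_i$, then
$\nu=\gamma_i$ and the principal part is trivial, so we get
$(Z^{\gamma_i},z_{\gamma_i})$. Otherwise we get the germ at a map, which is
smooth (see \ref{tangent}).
\end{proof}

\subsubsection{}\label{mult}
Let $m(\gamma)$ be the multiplicity of $\Lambda_\Delta$ in $SS(IC(Z^\gamma))$.

\medskip

{\bf Corollary.}
$SS(IC_\theta)=\sum_\Gamma m(\gamma_1)\cdots m(\gamma_n)\,
\overline{T^*_{\fD_\Gamma}\BP_\theta}$.

\begin{proof}
Near a point of $\fD_\Gamma$ the space $\CQ_\theta$ is the product of a smooth
germ and the germs $(Z^{\gamma_i},z_{\gamma_i})$. The stratum is the product of
the smooth germ and the diagonals, and $SS(IC_\theta)$ is the product of the
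cycles of the factors. This gives the stated multiplicities.

Now let $\Lambda_X$ be any component. Near its generic point $X$ lies in one
stratum $\fD_\Gamma$. So it is the product of the smooth germ and of germs
$X_i\subset\Delta$ such that $\Lambda_{X_i}$ occurs in $SS(IC(Z^{\gamma_i}))$.
By translation invariance $X_i$ is not a point. Hence
$X=\overline{\fD}_\Gamma$.
\end{proof}

Thus the formula of Theorem \ref{main} is equivalent to
\begin{equation}\label{goal}
m(k\beta)=\binom{r_\beta}{k}\qquad(\beta\text{ primitive},\ k\ge1).
\end{equation}

\subsubsection{Higher genus}
Let $C$ be any smooth projective connected curve. The stack
$\overline{\Bun}_P$ of \cite{bg} classifies $G$-bundles $\CF$ on $C$ with a
quasisection $s$ of $\CF/P$, and it is stratified by type. {\em The formula of
Theorem \ref{main} holds for its IC sheaf as well.} To see this it suffices to
find smooth charts of the above product form, and we do so as in \cite{bfgm}.

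Fix $x\in C$. By \cite{ds} a bundle $\CF$ has a reduction $\CF^-$ to $P^-$ with
$H^1(C,(\fg/\fp^-)_{\CF^-}(-x))=0$. Such a reduction moves freely at $x$, so we
may take it transversal to $\bar s$ there. At this point the stack of pairs
$(\CF^-,s)$ is smooth over $\overline{\Bun}_P$. The divisors $D_j$ are defined
as before, and outside $D$ the section $\bar s$ reduces $\CF^-$ to $M$. Hence a
pair $(\CF^-,s)$ amounts to an $M$-bundle, the divisors $D_j$, and a gluing
datum along $D$. Pass to a smooth chart of $\Bun_M$ and trivialize the
$M$-bundle near $D$. The gluing datum becomes a principal part with poles
bounded by the $D_j$. We obtain the product of a smooth germ and of germs of
spaces $Z^\nu$, to which Proposition \ref{fact} applies.

\subsection{Stalks and Euler obstructions}\label{stalks}
Let $H=\sum_{\gamma\in\BN[J]}H_\gamma q^\gamma$ be a power series with $H_0=1$.
We denote by $\langle H\rangle$ the function on $Z^\theta$, or on $\BA^\theta$,
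with value $\prod_iH_{\gamma_i}$ at the points of type
$\lbr\gamma_1,\dots,\gamma_n\rbr$.

Let $n_\gamma$ be the dimension of the centralizer $\cg_\gamma^{\ce}$ of $\ce$
in $\cg_\gamma$. By \cite[\S7]{bfgm} the IC stalk at a point of type
$\lbr\gamma_1,\dots,\gamma_n\rbr$ lives in degrees of the same parity as the
dimension of the space, and its total dimension is
$\prod_i\dim\Sym(\bigoplus_{\gamma>0}\cg_\gamma^{\ce})_{\gamma_i}$. Therefore
\begin{equation}\label{K}
\chi(IC(Z^\theta))=(-1)^{\dim Z^\theta}\langle K\rangle,\qquad
K=\prod_{\gamma>0}(1-q^\gamma)^{-n_\gamma}.
\end{equation}
Proposition \ref{fact} also gives $\Eu_{Z^\theta}=\langle E\rangle$, where
$E=1+\sum_{\gamma>0}\Eu_{Z^\gamma}(z_\gamma)q^\gamma$.

Let $\pi_M$ be the product of the positive roots of $M$, and let $w_\alpha$ be
the reflection in a root $\alpha$. For $\gamma>0$ we put
$$a_\gamma=\frac1{\pi_M}\sum_{\alpha\in R(U),\ \bar\alpha=\gamma}
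w_\alpha(\pi_M).$$
The sum is anti-invariant under the Weyl group of $M$ and has the same degree
as $\pi_M$. Hence $a_\gamma$ is a constant.

We will derive (\ref{goal}) from the next three statements.

\subsubsection{}\label{euler}
{\bf Theorem.} $E=\prod_{\gamma>0}(1-q^\gamma)^{-a_\gamma}$.

\subsubsection{}\label{special}
{\bf Proposition.} {\em The difference $n_\gamma-a_\gamma$ equals $r_\gamma$ if
$\gamma$ is primitive, and $0$ otherwise. Moreover,
$\sum_\beta r_\beta=\delta(\BZ[J])$.}

\subsubsection{}\label{generic}
{\bf Lemma.} {\em Let $0<\theta'\le\theta$, and let
$\iota:A^{\theta'}\to A^\theta$ multiply $s_j$ by
$(t-1)^{\theta_j-\theta'_j}$. If $\zeta$ is a generic covector conormal to
$\Delta$ at $z_\theta$, then $\iota^*\zeta\notin\Lambda_{Z^{\theta'}}$.}

\medskip

For example, for $G_2/P_2$ we have $n_1=n_2=n_3=1$ and
$(a_1,a_2,a_3)=(-1,1,1)$. So $K/E=(1-q)^{-2}$, and the nonzero multiplicities
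are $m(1)=2$, $m(2)=1$.

\subsection{Reduction to the configuration space}
Let $\theta=k\beta$. List the primitive elements as $\beta_1,\beta_2,\dots$,
each element $\gamma$ being repeated $r_\gamma$ times. By \ref{euler} and
\ref{special},
$$K=E\cdot N,\qquad N=\prod_l(1-q^{\beta_l})^{-1}.$$
Adding a defect is a finite map
$\add:Z^{\theta'}\times\BA^{\theta-\theta'}\to Z^\theta$. It is given by
multiplication of polynomials, so it extends to the ambient spaces. Its fiber
over $s$ is the set of subdivisors of degree $\theta-\theta'$ of the defect of
$s$. Consequently
\begin{equation}\label{conv}
\langle K\rangle=\sum_{0\le\theta'\le\theta}
\add_*\bigl(\Eu_{Z^{\theta'}}\boxtimes\langle N\rangle\bigr).
\end{equation}
We compute the multiplicity of $\Lambda_\Delta$ in each summand. The summands
are translation invariant. So a function is a test function for $\Delta$ at
$z_\theta$ as soon as its differential is a generic conormal covector and its
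restriction to $\Delta$ is nondegenerate.

\subsubsection{}
Let $\theta'>0$, and let $f$ be such a function. The only preimage of
$z_\theta$ has first component $z_{\theta'}$. By Lemma \ref{generic} the first
component of $d(f\circ\add)$ at this point lies outside
$\Lambda_{Z^{\theta'}}$. By \ref{constr}~a) and the properness of $\add$, the
multiplicity is zero.

\subsubsection{}
The summand with $\theta'=0$ is the function $\langle N\rangle$ on
$\BA^\theta$. It is the sum, over all $(k_l)$ with $\sum k_l\beta_l=\theta$, of
the direct images of the constant function 1 under the finite maps
$$\prod_l\Sym^{k_l}\BA^1\to\BA^\theta,\qquad(D_l)\mapsto\sum\beta_lD_l.$$
Take $d\ge\max(2,\max_j\theta_j)$ and linear forms $c_1,\dots,c_d$ on $\BC[J]$,
generic subject to $c_1(\theta)=0$. Then
$$f\Bigl(\sum_i\gamma_ix_i\Bigr)=\sum_{h=1}^d\sum_ic_h(\gamma_i)(x_i-1)^h$$
is a test function for $\Delta\subset\BA^\theta$ at $z_\theta$. Its pullback is
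$\sum_{l,h}c_h(\beta_l)p_h(D_l)$, where $p_h$ is the $h$-th power sum centered
at 1. The $p_h(D_l)$ with $h\le k_l$ are coordinates. Those with $h>k_l$ vanish
to second order at the preimage of $z_\theta$.

So the pullback has nonzero differential there if some $k_l\ge2$, or if $k_l=1$
for some $\beta_l\ne\beta$. There remain $\binom{r_\beta}k$ collections
$(k_l)$. For each of them the pullback has a nondegenerate critical point on
$\BA^k$, which contributes $(-1)^k$.

By (\ref{K}) and (\ref{conv}) we get $m(k\beta)=\pm\binom{r_\beta}k$. Since
$m(k\beta)\ge0$, this is (\ref{goal}). Proposition \ref{special} is proved in
Section 4, and we now turn to \ref{euler} and \ref{generic}.

\subsection{Two-pointed quasimaps}\label{relation}
Fix $\theta>0$. Let $\fX$ be the stack of pairs $(C,s)$, where $C$ is a chain
and $s$ is a quasimap of degree $\theta$. We require that $s$ have nonzero
degree on each component, have no defect at $0$ and $\infty$, and send $\infty$
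to $o$. This is a closed substack of the stack of stable two-pointed genus zero
quasimaps to the toric variety $\BP$. So by \cite[\S\S3--4]{ck} it is a proper
Deligne--Mumford stack. The group $P$ acts on it, and evaluation at $0$ is an
equivariant map $\ev:\fX\to Y$.

Let $\Psi$ be the function on $\fX$ equal to $\Eu_\fX$ where $C$ is
irreducible, and to zero elsewhere. We view $\underline\Psi=\Psi/|\Aut|$ as a
function on the coarse moduli space, and put $F=\ev_*\underline\Psi$. This is a
$P$-invariant constructible function on $Y$. For $y\in Y^T$ let $\epsilon_y$ be
the product of the weights of $T_yY$.

\medskip

{\bf Proposition.} $\sum_{y\in Y^T}F(y)/\epsilon_y=0$.

\subsection{Fixed points}\label{fixed}
Let us check that Proposition \ref{relation} implies Theorem \ref{euler}. The
part of $\fX$ where $C$ is irreducible is the quotient of an open subset of
$Z^\theta$ by the group $\BC^*$ of dilations of $t$. On this part
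$\Psi=\langle E\rangle$. For $y\in Y^T$ the Euler integral defining $F(y)$ can
be taken over the $T$-fixed points of the coarse space. They are of two kinds.

\subsubsection{}
Suppose that $\bar s$ is constant. Then $y=o$, and $s$ is a colored divisor on
$\BC^*$ up to dilation. The ordered $n$-tuples of distinct points of $\BC^*$ up
to dilation form the variety $M_{0,n+2}$, of Euler characteristic
$(-1)^{n-1}(n-1)!$. Because of the weight $1/|\Aut|$, forgetting the order
divides the integral by $n!$. The contribution is therefore
$$\sum_{n\ge1}\frac{(-1)^{n-1}}n
\sum_{\substack{\gamma_1+\dots+\gamma_n=\theta\\ \gamma_i>0}}
E_{\gamma_1}\cdots E_{\gamma_n}=(\log E)_\theta.$$

\subsubsection{}
Suppose that $\bar s$ is not constant. The identity component of the stabilizer
of $s$ in $T\times\BC^*$ maps onto $T$. It also maps onto $\BC^*$, since
otherwise the image of $\bar s$ would lie in the finite set $Y^T$. Hence the
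defect is dilation invariant, and so it is zero. Also $\bar s(\BC^*)$ is a
single $T$-orbit.

The irreducible $T$-stable curves through $o$ are indexed by $\alpha\in R(U)$.
The curve of $\alpha$ has degree $\bar\alpha$ and joins $o$ to $w_\alpha o$.
Thus $\theta=k\bar\alpha$, and $s$ is the $k$-fold cover of this curve totally
ramified at $0$ and $\infty$. It has $k$ automorphisms and $\Psi(s)=1$. So it
contributes $1/k$ to $F(w_\alpha o)$.

\subsubsection{}
Up to sign, $\epsilon_o\pi_M$ is the product of all positive roots. Hence
$\epsilon_o/\epsilon_{w_\alpha o}=-w_\alpha(\pi_M)/\pi_M$, and Proposition
\ref{relation} becomes
$$(\log E)_\theta=\sum_{k\bar\alpha=\theta}\frac1k\,
\frac{w_\alpha(\pi_M)}{\pi_M}=\sum_{k\gamma=\theta}\frac{a_\gamma}k.$$
Taken for all $\theta>0$, this is Theorem \ref{euler}.

\subsection{Richardson covectors}
We identify $\fg^*$ with $\fg$ by the Killing form. Let $\mu:T^*Y\to\fg$ be the
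moment map. It is proper, and its image consists of nilpotent elements. We say
that $\xi\in T^*Y$ is {\em Richardson} if $\mu^{-1}(\mu(\xi))$ is finite. This
is an open condition. By Richardson's theorem (see \cite[Ch.~7]{cm}) it holds
for generic $\xi\in T^*_oY=\fu$.

\subsubsection{}\label{key}
{\bf Key Proposition.} {\em Let $\CZ\subset\CA$ be as in \ref{based}, with
$\theta>0$, and let $p\in\CZ$ have no defect at $0$. Let $g$ be a holomorphic
function on $\BP$ near $y=\ev(p)$ such that $d_y(g|_Y)$ is Richardson. Then
$d_p(g\circ\ev)\notin\Lambda_\CZ$.}

\medskip

We prove it in Section 3. It implies Lemma \ref{generic} and Proposition
\ref{relation} as follows.

\subsubsection{Proof of Lemma \ref{generic}}
The condition on $\zeta$ is Zariski open, so one example is enough. Take
$\zeta=d(g\circ\ev)$ with $d_o(g|_Y)$ Richardson. It is conormal to $\Delta$
because $\ev$ is constant on $\Delta$. Since $\ev\circ\,\iota=\ev$, the Key
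Proposition for $Z^{\theta'}$ applies to $\iota^*\zeta$. $\Box$

\subsubsection{Proof of Proposition \ref{relation}}
Let $y\in Y$, and let $d_y(g|_Y)$ be Richardson. We claim that $\Phi_gF(y)=0$.

Take a point $p\in\fX$ over $y$ whose chain has $n$ nodes. Let $\CC\to S$ be a
versal deformation of the chain, the coordinates on $S$ being the $n$ smoothing
parameters. The corresponding space $\CZ$ is a smooth chart of $\fX$ at $p$. By
Proposition \ref{fact}, on this chart
$$\Psi=\sum_{S'}(-1)^{n-\dim S'}\Eu_{\CZ|_{S'}},$$
where $S'$ runs over the coordinate subspaces of $S$. The Key Proposition for
the families over the $S'$, together with \ref{constr}~a), gives
$\Phi_{g\circ\ev}\Psi(p)=0$.

Near $p$ the stack $\fX$ is the quotient of an analytic germ $V$ by the finite
group $\Aut(p)$. The function $|\Aut(p)|\cdot\underline\Psi$ is the direct
image of $\Psi$ under the finite map $V\to V/\Aut(p)$. Hence
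$\Phi_{g\circ\ev}\underline\Psi(p)=0$ too. The coarse space is compact, so the
claim follows.

Now write $F=\sum c_X\Eu_X$, where $X$ runs over the closures of $P$-orbits,
and suppose $c_X\ne0$. By the claim and \ref{constr}~b), a generic covector of
$\Lambda_X$ is not Richardson. Since $\mu(\Lambda_X)\subset\fp^\perp=\fu$, we
conclude that
$$\dim\mu(\Lambda_X)<\dim\fu=\dim\Lambda_X.$$
Hence $\mu_*[\Lambda_X]=0$ in the $T$-equivariant Borel--Moore homology of
$\fu$. The only fixed point of $\fu$ is $0$, and the fixed points of $T^*Y$ are
those of $Y$. So the localization theorem gives
$$\sum_{y\in Y^T}\frac{[\Lambda_X]|_y}{\epsilon_y^2}=0.$$
Finally, $[\Lambda_X]|_y=(-1)^{\dim X}\Eu_X(y)\,\epsilon_y$. This formula goes
back to \cite{r}; for any $T$-stable subvariety and any isolated fixed point it
follows from \cite[Theorem 1.1]{amss} at $\hbar=0$ and \cite[\S6]{w}. Thus
$\sum_y\Eu_X(y)/\epsilon_y=0$ for every $X$ occurring in $F$. $\Box$

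\section{The proof of the Key Proposition}

\subsection{Tangent spaces}\label{tangent}
For $y\in Y$ let $\fp_y\subset\fg$ be its stabilizer, and let
$\fr_y=[\fp_y,\fp_y]^\perp$ be the solvable radical of $\fp_y$. The nilpotent
elements of $\fr_y$ form the subspace $\mu(T_y^*Y)$.

Let $C=\CC_b$, and let $s\in\CZ_b$ be a map. The preimage of $Y$ in
$\prod_j(V_j-0)$ is a single $G$-orbit, isomorphic to $G/[P,P]$. We may view
$s$ as a section of a bundle over $C$ with this fiber. The pullback $\CE$ of
the vertical tangent bundle is the image of
$$\fg\otimes\CO_C\to\bigoplus_jL_j\otimes V_j,\qquad x\mapsto xs.$$
Hence $\CE^*$ is the subbundle of $\fg\otimes\CO_C$ with fiber
$\fr_{\bar s(t)}$ at $t\in C$. As $\CE(-\infty)$ is a quotient of
$\fg\otimes\CO_C(-\infty)$, we have $H^1(C,\CE(-\infty))=0$. So $\CZ_b$ is
smooth at $s$, and
$$T_s\CZ_b=H^0(C,\CE(-\infty)).$$

\subsection{Residues}\label{residues}
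Let $t_0=0,t_1,\dots,t_m$ be distinct smooth points of $C-\infty$, and let
$\omega_C$ be the dualizing sheaf. The sheaf $\omega_C(t_i+\infty)$ has no
$H^1$, and it has a unique section $\omega_i$ with residue 1 at $t_i$. Since
$C$ is a chain, $\omega_0$ trivializes $\omega_C(0+\infty)$. Therefore for
$i\ge1$ the ratio $h_i=\omega_i/\omega_0$ is a regular function on $C-t_i$.

\medskip

{\bf Lemma.} {\em Let $e_i\in\CE^*_{t_i}=\fr_{\bar s(t_i)}$, $0\le i\le m$.
Suppose that $\sum_i\langle e_i,\dot s(t_i)\rangle=0$ for all
$\dot s\in T_s\CZ_b$. Then}
$$e_0+\sum_{i=1}^mh_i(t)e_i\in\fr_{\bar s(t)}\qquad
\text{for all }t\in C-\{t_1,\dots,t_m\}.$$

\begin{proof}
We look for a section $\eta$ of $\CE^*\otimes\omega_C(\infty+\sum t_i)$ with
residue $e_i$ at each $t_i$. The obstruction lies in
$H^1(C,\CE^*\otimes\omega_C(\infty))=H^0(C,\CE(-\infty))^*$. It is the
functional $\dot s\mapsto\sum\langle e_i,\dot s(t_i)\rangle$, so $\eta$ exists.
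View $\eta$ as a $\fg$-valued form. Then $\eta-\sum e_i\omega_i$ is a section
of $\fg\otimes\omega_C(\infty)$, hence zero. Dividing by $\omega_0$ we obtain
the Lemma.
\end{proof}

\subsection{}
Suppose that the Key Proposition fails at a point $p$ over $b\in S$. By
Proposition \ref{fact} the maps form a smooth dense open subset of $\CZ$. So
there are maps $p_n\in\CZ_{b_n}$ tending to $p$, and covectors
$\zeta_n\in T^*_{p_n}\CA$ which vanish on $T_{p_n}\CZ_{b_n}$ and tend to
$d_p(g\circ\ev)$.

Choose disjoint local sections $t_1,\dots,t_m$ of $\CC\to S$ which avoid the
nodes, the marked points and the defect of $p$. Put so many of them on each
component of $\CC_b$ that a section of any $L_j|_{\CC_b}$ is determined by its
values at these points. The same is then true on the nearby fibers. Let
$t_0=0$, and trivialize the $L_j$ along all the $t_i$.

The covectors $\zeta_n-d_{p_n}(g\circ\ev)$ tend to zero, and evaluation at
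$t_1,\dots,t_m$ embeds the vertical tangent bundle of $\CA$ as a subbundle of a
trivial bundle. Hence on vertical tangent vectors we can write
$$\zeta_n(\dot s)=\sum_{i=0}^m\langle\zeta_{n,i},\dot s(t_i)\rangle,\qquad
\zeta_{n,i}\in\bigoplus_jV_j^*,$$
where the term with $i=0$ is $d_{p_n}(g\circ\ev)$, and $\zeta_{n,i}\to0$ for
$i\ge1$. Define $e_{n,i}\in\fr_{\bar p_n(t_i)}$ by
$\langle e_{n,i},x\rangle=\langle\zeta_{n,i},x\,p_n(t_i)\rangle$ for $x\in\fg$.
Then
$$e_{n,0}\to e:=\mu\bigl(d_y(g|_Y)\bigr),\qquad e_{n,i}\to0\quad(i\ge1).$$
By Lemma \ref{residues},
\begin{equation}\label{higgs}
e_{n,0}+\sum_{i=1}^mh_i(t)e_{n,i}\in\fr_{\bar p_n(t)}\qquad
\text{for all }t\in\CC_{b_n}-\{t_1,\dots,t_m\}.
\end{equation}
The forms $\omega_i$ vary holomorphically with the curve, by the vanishing of
$H^1$. So each $h_i$ is a holomorphic function on the total space $\CC$ away
from the section $t_i$.

\subsection{}
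The element $e$ is nilpotent and $\mu^{-1}(e)$ is finite. Hence the set
$Y_e=\{y'\in Y: e\in\fr_{y'}\}$ is finite. Choose an affine open subset
$Y_0\subset Y$ which contains $Y_e$ and the points
$\bar p(t_1),\dots,\bar p(t_m)$.

The map $\bar p_n$ has degree $\theta>0$, so its image is not contained in
$Y_0$. Pick $x_n\in\CC_{b_n}$ with $\bar p_n(x_n)\notin Y_0$. After passing to
a subsequence, $x_n\to x\in\CC_b$ and $\bar p_n(x_n)\to y'\notin Y_0$.

If $x=t_i$ for some $i\ge1$, then $p$ has no defect at $x$, and so
$y'=\bar p(t_i)\in Y_0$. Otherwise the numbers $h_i(x_n)$ stay bounded. Then
(\ref{higgs}) at $t=x_n$ gives $e\in\fr_{y'}$ in the limit, and so
$y'\in Y_e\subset Y_0$. Both cases are impossible.

This proves the Key Proposition \ref{key}, and with it Theorem \ref{euler}.
$\Box$

\section{The proof of Proposition \ref{special}}

\subsection{Special orbits}\label{facts}
Let $\fh$ be a reductive Lie algebra with Weyl group $W$. For a nilpotent orbit
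$\BO$ we put $b(\BO)=\frac12(\dim\fh-\rk\fh-\dim\BO)$. We write $\mathbf a$ for
Lusztig's $a$-function on the irreducible representations of $W$; it is
constant on families. We use the following facts.

a) The Springer correspondence matches the special orbits with the special
representations, one in each family. If $\BO$ is special and corresponds to
$\sigma$, then $\mathbf a(\sigma)=b(\BO)$. See \cite[Ch.~4, 13]{lu},
\cite[Ch.~11--13]{ca}.

b) Spaltenstein's duality $d$ takes all orbits to special ones, and
$d^2\BO=\BO^\spc$. On special orbits it corresponds to tensoring the families
with $\sgn$. It takes the orbit of a principal nilpotent of a Levi subalgebra
$\fl$ to the Richardson orbit of $\fl$. In particular Richardson orbits, and
hence even orbits, are special. See \cite[Ch.~III]{sp}, \cite[Ch.~6--8]{cm}.

c) The representation corresponding to the Richardson orbit of $\fl$ is
Macdonald's representation, generated by the product of the positive roots of
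$\fl$. Its $\mathbf a$-value is the number of these roots. See \cite{ls}.

d) The sum of all reflections of $W$ acts on an irreducible representation
$\sigma$ by the scalar $\mathbf a(\sigma\otimes\sgn)-\mathbf a(\sigma)$. See
\cite[\S2]{gi}.

\subsection{}\label{sum}
{\bf Lemma.} {\em For any subgroup $\Sigma\subset\BZ[J]$ we have
$\sum_{0<\gamma\in\Sigma}(n_\gamma-a_\gamma)=\delta(\Sigma)$.}

\begin{proof}
Let $\fh=\cg_\Sigma$, and let $\BO\subset\fh$ be the orbit of $\ce$. The
centralizer of $\ce$ in $\cm$ has dimension $\rk\fh$, and $\cg_{-\gamma}$ is
dual to $\cg_\gamma$. Therefore $\sum_{0<\gamma\in\Sigma}n_\gamma=b(\BO)$.

Let $\sigma$ be the representation of the Weyl group of $\fh$ generated by
$\pi_M$. An invariant form makes $\pi_M$ proportional to the product of the
positive roots of $\cm$. So by \ref{facts}~b), c), $\sigma$ corresponds to
$d\BO$. The Weyl group of $M$ contains $\mathbf a(\sigma)$ reflections, and
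each of them sends $\pi_M$ to $-\pi_M$. Applying \ref{facts}~d) to the vector
$\pi_M$ we find
$$\sum_{0<\gamma\in\Sigma}a_\gamma=\mathbf a(\sigma\otimes\sgn)
=b(d^2\BO)=b(\BO^\spc).$$
It remains to note that $b(\BO)-b(\BO^\spc)=\delta(\Sigma)$.
\end{proof}

\subsection{}\label{divisible}
{\bf Lemma.} {\em If $\beta$ is primitive and $k\ge2$, then $\ce$ is special in
$\cg_{\BZ k\beta}$.}

\begin{proof}
The algebra $\fl=\cg_{\BZ\beta}$ is a Levi subalgebra of $\cg$, and we may
assume $\fl\ne\cm$. Its simple roots are those of $\cm$ and one more root
$\check\alpha_0$. The root lattice of $\fl$ is a direct summand of that of
$\cg$, so $\check\alpha_0$ has degree $\beta$. Let $\fs$ be the simple factor
of $\fl$ containing $\check\alpha_0$. In the other factors $\ce$ is principal,
so we may discard them. We grade $\fs$ by the coefficient of $\check\alpha_0$,
and denote by $\fs_{(k)}$ the sum of the components of degree divisible by $k$.

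Suppose that $k$ is even. The neutral element of the standard
$\mathfrak{sl}_2$-triple of $\ce$ takes the value 2 on the simple roots of
$\cm$, and an integer value on $\check\alpha_0$. So it takes even values on all
roots of $\fs_{(k)}$. Thus $\ce$ is even there, hence special.

If $k$ exceeds the coefficient of $\check\alpha_0$ in the highest root, then
$\fs_{(k)}=\fs\cap\cm$ and $\ce$ is principal.

In the remaining cases $k$ is 3 or 5 and $\fs$ is exceptional. The algebra
$\fs_{(k)}$ is semisimple, and it is the centralizer of an element of order $k$
in the adjoint group. So its diagram is obtained from the extended Dynkin
diagram of $\fs$ by deleting a vertex with label $k$. The possibilities are
$$A_2\subset G_2,\quad A_2+\tilde A_2\subset F_4,\quad 3A_2\subset E_6,\quad
A_5+A_2\subset E_7,$$
and $A_8$, $2A_4$, $E_6+A_2$ in $E_8$. In type $A$ all orbits are special, so
only $E_6+A_2$ is left. Here $\fs\cap\cm$ is a Levi subalgebra of semisimple
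rank 7 both in $E_8$ and in $E_6+A_2$. Hence its type is $E_6+A_1$, $D_5+A_2$
or $A_4+A_1+A_2$. The component of $\ce$ in $E_6$ then has Bala--Carter label
$E_6$, $D_5$ or $A_4+A_1$. All three orbits are special \cite[\S8.4]{cm}.
\end{proof}

\subsection{}
Fix a primitive $\beta$. By Lemmas \ref{sum} and \ref{divisible} we have
$\sum_{l\ge1}(n_{lk\beta}-a_{lk\beta})=0$ for each $k\ge2$. Both $n_{k\beta}$
and $a_{k\beta}$ vanish for large $k$, so descending induction gives
$n_{k\beta}=a_{k\beta}$ for all $k\ge2$. Lemma \ref{sum} for $\Sigma=\BZ\beta$
now gives $n_\beta-a_\beta=r_\beta$. For $\Sigma=\BZ[J]$ it gives
$\sum_\beta r_\beta=\delta(\BZ[J])$.

Proposition \ref{special} is proved, and so is Theorem \ref{main}. $\Box$

\begin{thebibliography}{BFGM}

\bibitem[AMSS]{amss} P.~Aluffi, L.~Mihalcea, J.~Sch\"urmann, C.~Su, Shadows of
characteristic cycles, Verma modules, and positivity of
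Chern--Schwartz--MacPherson classes of Schubert cells, Duke Math. J. {\bf 172}
(2023); arXiv:1709.08697.

\bibitem[BFGM]{bfgm} A.~Braverman, M.~Finkelberg, D.~Gaitsgory, I.~Mirkovi\'c,
Intersection cohomology of Drinfeld's compactifications, Selecta Math. {\bf 8}
(2002), 381--418; erratum, {\bf 10} (2004), 429--430.

\bibitem[BG]{bg} A.~Braverman, D.~Gaitsgory, Geometric Eisenstein series,
Invent. Math. {\bf 150} (2002), 287--384.

\bibitem[BMO]{bmo} A.~Braverman, D.~Maulik, A.~Okounkov, Quantum cohomology of
the Springer resolution, Adv. Math. {\bf 227} (2011), 421--458.

\bibitem[C]{ca} R.~Carter, Finite groups of Lie type, Wiley, 1985.

\bibitem[CK]{ck} I.~Ciocan-Fontanine, B.~Kim, Moduli stacks of stable toric
quasimaps, Adv. Math. {\bf 225} (2010), 3022--3051.

\bibitem[CM]{cm} D.~Collingwood, W.~McGovern, Nilpotent orbits in semisimple
Lie algebras, Van Nostrand Reinhold, 1993.

\bibitem[DS]{ds} V.~Drinfeld, C.~Simpson, $B$-structures on $G$-bundles and
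local triviality, Math. Res. Lett. {\bf 2} (1995), 823--829.

\bibitem[EM]{em} S.~Evens, I.~Mirkovi\'c, Characteristic cycles for the loop
Grassmannian and nilpotent orbits, Duke Math. J. {\bf 97} (1999), 109--126.

\bibitem[FKM]{fkm} M.~Finkelberg, A.~Kuznetsov, I.~Mirkovi\'c, The singular
supports of IC sheaves on Quasimaps' spaces are irreducible, arXiv preprint,
May 1997.

\bibitem[FM]{fm} M.~Finkelberg, I.~Mirkovi\'c, Semiinfinite flags. I. Case of
global curve $\BP^1$, Amer. Math. Soc. Transl. Ser.~2 {\bf 194} (1999),
81--112.

\bibitem[GI]{gi} M.~Geck, L.~Iancu, Ordering Lusztig's families in type $B_n$,
J. Algebraic Combin. {\bf 38} (2013); arXiv:1205.3762.

\bibitem[K]{k} A.~Kuznetsov, Laumon's resolution of Drinfeld's compactification
is small, Math. Res. Lett. {\bf 4} (1997), 349--364.

\bibitem[La]{la} G.~Laumon, Un analogue global du c\^one nilpotent, Duke Math.
J. {\bf 57} (1988), 647--671.

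\bibitem[Lu]{lu} G.~Lusztig, Characters of reductive groups over a finite
field, Ann. of Math. Studies {\bf 107}, Princeton, 1984.

\bibitem[LS]{ls} G.~Lusztig, N.~Spaltenstein, Induced unipotent classes,
J. London Math. Soc. {\bf 19} (1979), 41--52.

\bibitem[R]{r} W.~Rossmann, Equivariant multiplicities on complex varieties,
Ast\'erisque {\bf 173--174} (1989), 313--330.

\bibitem[Sch]{sch} J.~Sch\"urmann, A general intersection formula for
Lagrangian cycles, Compos. Math. {\bf 140} (2004); arXiv:math/0201300.

\bibitem[Sp]{sp} N.~Spaltenstein, Classes unipotentes et sous-groupes de Borel,
Lecture Notes in Math. {\bf 946}, Springer, 1982.

\bibitem[Su]{su} C.~Su, Equivariant quantum cohomology of cotangent bundle of
$G/P$, Adv. Math. {\bf 289} (2016), 362--383.

\bibitem[T]{th} J.~F.~Thomsen, Irreducibility of
$\overline M_{0,n}(G/P,\beta)$, Internat. J. Math. {\bf 9} (1998), 367--376.

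\bibitem[W]{w} A.~Weber, Equivariant Chern classes and localization theorem,
J. Singul. {\bf 5} (2012); arXiv:1110.5515.

\end{thebibliography}

\end{document}
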